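\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem*{mainprop}{Proposition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\PGL}{\operatorname{PGL}}

\title[The Ramadanov conjecture near the ball]{The Ramadanov conjecture in a $C^{2}$ neighborhood of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
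\begin{abstract}
We prove that a smoothly bounded domain in $\bC^{n+1}$, $n\ge2$, which is $C^{2}$-close to the ball is biholomorphic to it if the logarithmic coefficient of its Bergman kernel vanishes on the boundary. The proof combines a subelliptic equation for the Chern--Moser tensor with an induction on the size of normal coordinates.
\end{abstract}
\maketitle

\section{Introduction}
The singularity of the Bergman kernel reflects the CR geometry of the boundary. For a smoothly bounded strictly pseudoconvex domain $\Omega=\{\rho>0\}\subset\bC^{n+1}$, Fefferman \cite{F1} showed that the kernel on the diagonal has the form
\[
K=\varphi\rho^{-n-2}+\psi\log\rho,\qquad \varphi,\psi\in C^{\infty}(\ol\Omega).
\]
The ball has $\psi=0$. The {\em Ramadanov conjecture} \cite{R} asserts that $\psi$ vanishes to infinite order on $\pa\Omega$ only if $\pa\Omega$ is spherical, that is, locally CR equivalent to the unit sphere $S$.

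In $\bC^{2}$ this was proved by Burns and Graham \cite{G2} and by Boutet de Monvel \cite{B}, through a computation at one boundary point. No local proof can exist in higher dimensions, since Engli\v s and Zhang \cite{EZ} found non-spherical circle bundles with no logarithmic term. For domains in $\bC^{n+1}$ with $n\ge2$, the conjecture is open.

There is a parallel question for the complex Monge--Amp\`ere operator $J$. One can choose $\rho$ so that $J(\rho)=1+\calO\rho^{n+2}$ \cite{F2}, and the boundary value of $\calO$ is called the {\em obstruction function}. It vanishes exactly when the Cheng--Yau solution of $J(u)=1$ is smooth up to the boundary \cite{LM,G3}.

Both questions have been studied near the ball. In $\bC^{2}$, where $\psi|_{\pa\Omega}$ is a multiple of $\calO$, Curry and Ebenfelt \cite{CE} proved that $\calO=0$ characterizes the ball within a $C^{1}$ neighborhood; see \cite{GKLS} for ellipsoids. In higher dimensions, Hirachi \cite{H} verified the conjecture for real ellipsoids close to the ball. Lu and Tian \cite{LT} proved an analogue for the Szeg\H o kernel of circular domains close to the ball in a high $C^{k}$ norm, and this was recently extended to circle bundles over Hermitian symmetric spaces \cite{LPZ}. Infinitesimal rigidity of the sphere for the equation $\calO=0$ follows from the second variation formula of Hirachi, Marugame and Matsumoto \cite{HMM}.

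We settle the problem near the ball in all higher dimensions, with no symmetry assumed and with only two derivatives controlled. Let us say that $\Omega$ is {\em $\ep$-close to the ball} if it is bounded by
\[
M=\{(1+f(\zeta))\zeta:\zeta\in S\},\qquad f\in C^{\infty}(S),\quad\|f\|_{C^{2}}\le\ep .
\]

\begin{mainthm}
For each $n\ge2$ there is $\ep>0$ such that the following are equivalent for any domain $\Omega\subset\bC^{n+1}$ which is $\ep$-close to the ball.
\begin{itemize}
\item[(a)] $\psi=0$ on $\pa\Omega$.
\item[(b)] $\calO=0$ on $\pa\Omega$.
\item[(c)] $\Omega$ is biholomorphic to the ball.
\end{itemize}
\end{mainthm}

Only the boundary value of $\psi$ enters (a). The theorem says nothing about domains far from the ball, for which the conjecture remains open.

The $C^{2}$ topology is the one in which strict pseudoconvexity is defined. On the other hand, $\psi$ involves $2n+6$ derivatives of $f$ and the Chern--Moser tensor $W$ involves four. The hypothesis thus gives no bound on the curvature, and the theorem does not follow from the implicit function theorem. We obtain the missing bounds from an equation on the Cartan bundle, where no choice of contact form or embedding is needed.

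\begin{mainprop}
If $\psi$ or $\calO$ vanishes on a strictly pseudoconvex hypersurface in $\bC^{n+1}$, $n\ge2$, then
\[
\calL_{n+1}\calL_{n}\cdots\calL_{-1}W=\calN .
\]
Here the $\calL_{j}$ are coercive second order operators with constant coefficients in the horizontal vector fields, and $\calN$ is a universal homogeneous polynomial in $W$ and its horizontal derivatives which has no linear terms.
\end{mainprop}

Here is the plan of the paper. In \S2 we recall the Cartan connection and compare the normal coordinates attached to different frames. In \S3 we prove the proposition and deduce an interior estimate for $W$. The theorem is proved in \S4. We show by induction on the scale that normal coordinates stay close to projective charts, starting from very small balls and ending with the whole sphere. An inversion then gives $W=0$.

\medskip
\noindent
{\em Notes.} Hirachi has announced a rigidity result for domains sufficiently close to the ball. I know of no published proof, and as far as I know that result requires closeness of derivatives of high order. The induction in \S4 is modeled on Reifenberg's method \cite{Re} and on Anderson's harmonic radius argument \cite{A}. The role of the proposition is that of the elliptic system for Bach-flat metrics in \cite{TV}. The control of frames by development of curves follows Frances \cite{Fr}.

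\medskip
\noindent
{\em Notations.} Greek indices and $a,b$ run from $1$ to $n$. A list of barred or unbarred indices is denoted by $I$, and its length by $|I|$. The letter $C$ stands for constants which do not depend on the hypersurface. For an element of a Lie group, $g=1+O(\tau)$ means that $g$ is within $C\tau$ of the identity.

\section{The Cartan connection and normal coordinates}
Let $\rho=\Im w-|z|^{2}$ on $\bC^{n}\times\bC$, and let $\bH=\{\rho=0\}$, with coordinates $z$ and $t=\Re w$. The Cayley transform
\[
\Phi(\zeta',\zeta_{n+1})=\Big(\frac{\zeta'}{1+\zeta_{n+1}},\ i\,\frac{1-\zeta_{n+1}}{1+\zeta_{n+1}}\Big)
\]
maps $S$ onto $\bH\cup\{\infty\}$ and $o=(0,1)$ to $0$. Let $G\subset\PGL(n+2,\bC)$ be the group preserving $\Phi(S)$, and let $P$ be the stabilizer of $0$. The Lie algebra is graded as $\fg=\fg_{-2}\oplus\dots\oplus\fg_{2}=\fg_{-}\oplus\fp$. We identify $\bH$ with the translation group $\exp\fg_{-}$ and with $\fg_{-}$, so that $s\mapsto sx$ is a one parameter subgroup for $x\in\bH$. The balls $B_{R}=\{x\in\bH:|w|\le R^{2}\}$ are star-shaped and satisfy $B_{R}B_{R'}\subset B_{R+R'}$. The dilations $\delta_{\lambda}(z,w)=(\lambda z,\lambda^{2}w)$ belong to $P$. The left invariant fields
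\[
Z_{\alpha}=\pa_{\alpha}+i\ol z_{\alpha}\pa_{t},\qquad Z_{\ol\alpha}=\ol{Z_{\alpha}},\qquad Z_{0}=-2i\pa_{t}
\]
satisfy $[Z_{\alpha},Z_{\ol\beta}]=\delta_{\alpha\beta}Z_{0}$.

A strictly pseudoconvex hypersurface $M\subset\bC^{n+1}$ carries a principal $P$-bundle $\pi\colon\calG\to M$ with a Cartan connection $\omega$ \cite{CM,CS}. We call the points of $\calG$ {\em frames}. The fields $X_{A}=\omega^{-1}(A)$, $A\in\fg$, satisfy
\begin{equation}\label{comm}
[X_{A},X_{B}]=X_{[A,B]-\kappa(A,B)},
\end{equation}
where $\kappa$ is the curvature. We keep the names $Z_{\alpha},Z_{\ol\alpha},Z_{0}$ for the corresponding fields on $\calG$. The following facts are classical for $n\ge2$; see \cite{CM,CS} for (1) and (2), and \cite{CM,F3,G2} for (3).
\begin{itemize}
\item[(1)] $\kappa(A,B)$ lies in $\fp$ and vanishes if $A\in\fp$. In particular each $X_{A}$ preserves the volume form of $\omega$.
\item[(2)] The lowest component of $\kappa$ is the Chern--Moser tensor $W\colon\calG\to\bV$, where $\bV$ is the space of trace-free tensors $U_{\alpha\gamma\ol\beta\ol\delta}$ symmetric in each pair of indices. It vanishes exactly when $M$ is spherical. If $h\in P$ multiplies the contact form at $0$ by $\lambda(h)^{2}$, then $|W(uh)|=\lambda(h)^{2}|W(u)|$. We give $W_{I}=Z_{I}W$ the {\em weight} $|I|+2$. By the Bianchi identity, the other components of $\kappa$ are universal polynomials in the $W_{I}$, of weights $3$, $4$ and $5$.
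\item[(3)] Each frame $u$ determines a formal Moser normal form $\rho=N_{u}(z,\ol z,t)$. Give the weight $k$ to those coefficients of $N_{u}$ whose monomials have degree $k+2$ for $\delta_{\lambda}$. Then $W_{I}(u)$ is a universal polynomial of weight $|I|+2$ in these coefficients. The values of $\psi$ and $\calO$ at the origin of the normal form are universal polynomials of weight $2n+4$.
\end{itemize}
By (3) we may regard $\psi$ and $\calO$ as functions on $\calG$. They differ from the original functions by positive factors.

We write $\calN_{k}$ for any universal polynomial of weight $k$ in the $W_{I}$ without linear terms. A vertical field maps $W_{I}$ to a linear combination of the $W_{I'}$ with $|I'|\le|I|$. Hence, by \eqref{comm}, the derivatives of $W$ obey the commutation relations of $\bH$ modulo terms $\calN_{k}$.

For a frame $u$ and $x\in\fg_{-}$, let $e_{u}(x)$ be the image of $u$ under the time one flow of $X_{x}$, when it exists. We call $\phi_{u}=\pi\circ e_{u}$ the {\em normal coordinates} of $u$; injectivity is not required. Set $\Psi_{u}(xh)=e_{u}(x)h$ for $h\in P$. Note that
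\begin{equation}\label{dil}
e_{u\delta_{\lambda}}(x)=e_{u}(\delta_{\lambda}x)\delta_{\lambda},\qquad
W_{I}(u\delta_{\lambda})=\lambda^{|I|+2}W_{I}(u).
\end{equation}

Fix $m=2\dim G+2$. We say that $u$ is {\em $(R,\tau)$-flat} if $e_{u}$ is defined on $B_{R}$ and $|W_{I}\circ e_{u}|\le\tau$ there for all weights up to $m$. Below, $\tau$ is small and constants may depend on the radii. For $x,y\in\fg_{-}$, the structure equation shows that $\beta(s)=s\,(e_{u}^{*}\omega)_{sx}(y)$ solves
\begin{equation}\label{ode}
\beta'=y-[x,\beta]+\kappa_{e_{u}(sx)}(x,\beta),\qquad\beta(0)=0 .
\end{equation}
For an $(R,\tau)$-flat frame, $\Psi_{u}^{*}\omega$ therefore differs from the Maurer--Cartan form $\omega_{G}$ by $O(\tau)$ on each compact subset of $B_{R}P$, and $\Psi_{u}$ is a local diffeomorphism.

\begin{lem}\label{develop}
Let $u$ be $(R,\tau)$-flat. Let $g(s)=c(s)k(s)$ be a curve in $G$, where $k(s)\in P$ and $c$ is a curve of bounded length in $B_{R/2}$. Then the curve $\gamma$ in $\calG$ with $\gamma(0)=\Psi_{u}(g(0))$ and $\omega(\gamma')=g^{-1}g'$ exists on the same interval, and
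\[
\gamma(s)=\Psi_{u}\big(c(s)(1+O(\tau))\big)k(s).
\]
The constant does not depend on $k$.
\end{lem}
\begin{proof}
By the equivariance of $\omega$, the condition on $\gamma$ says that $\gamma k^{-1}$ starts at $\Psi_{u}(c(0))$ and has velocity $c^{-1}c'$. Solve this equation for the form $\Psi_{u}^{*}\omega=\omega_{G}+O(\tau)$ and apply Gronwall's inequality.
\end{proof}

Suppose that $g$ ranges in a compact subset of $G$ and $gB_{R'}\subset B_{R/2}$. Applying the lemma to the curves $g\cdot(sy)$, we see that $u'=\Psi_{u}(g)$ is $(R',C\tau)$-flat, and that
\begin{equation}\label{transition}
\phi_{u'}=\phi_{u}\circ\xi\quad\text{on }B_{R'},\qquad \xi(y)=gy+O(\tau),
\end{equation}
with $\xi$ continuous.

Given a projective map $F\in\PGL(n+2,\bC)$, we say that $u$ is {\em $(F,R,\tau)$-adapted} if it is $(R,\tau)$-flat and
\[
|F(\phi_{u}(x))-x|\le\tau\quad\text{for }x\in B_{R}.
\]
The norm is that of $\bC^{n+1}$. Multiplying $F$ on the left by $1+O(\tau)$ only changes $\tau$ to $C\tau$.

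\begin{lem}\label{frames}
Let $u$ be $(F,R,\tau)$-adapted.
\begin{itemize}
\item[(i)] For $g$ as above, $\Psi_{u}(g)$ is $(g^{-1}F,R',C\tau)$-adapted.
\item[(ii)] If $h\in P$ and $uh$ is also $(F,R,\tau)$-adapted, then $h=1+O(\tau)$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) follows from \eqref{transition}. In (ii) no bound on $h$ is known beforehand. Take $y\in B_{R/4}$ and let $c(s)$ be the image of the point $sy$ under $h$. The coordinates of $c$ are rational functions of $s$ of bounded degree. So, up to its first exit from $B_{R/2}$, the curve $c$ has length bounded independently of $h$. Until then Lemma \ref{develop} gives $\phi_{uh}(sy)=\phi_{u}(c(s)+O(\tau))$. Applying $F$, we get $c(s)=sy+O(\tau)$. Thus $c$ does not exit for $s\le1$, and $hy=y+O(\tau)$ on $B_{R/4}$. This ball contains $n+3$ points in general position, and a projective map depends smoothly on their images.
\end{proof}

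\section{A subelliptic equation for the Chern--Moser tensor}
Consider the hypersurfaces $M_{s}=\{\rho=sf(z,\ol z,t)\}$. The {\em linearization} of a polynomial in the $W_{I}$ is its derivative at $s=0$, taken at the frames $\bH\subset G$. It is a left invariant operator in $f$. By homogeneity and $\operatorname{U}(n)$-equivariance, the linearization of $W$ is a multiple of
\[
(Df)_{\alpha\gamma\ol\beta\ol\delta}=\text{the trace-free part of }Z_{\alp ha}Z_{\gamma}Z_{\ol\beta}Z_{\ol\delta}f .
\]
The multiple is nonzero, as $W$ is the term of type $(2,2)$ in the normal form up to a constant. We normalize it to be $1$.

\begin{lem}\label{transfer}
The coefficients of $N_{u}$ are universal polynomials in the $W_{I}(u)$. A polynomial of weight $k$ in the $W_{I}$ with zero linearization coincides with some $\calN_{k}$ on every hypersurface.
\end{lem}
\begin{proof}
We first show that $D$ is injective on polynomials $f$ in normal form. If $Df=0$, then $M_{s}$ has curvature $O(s^{2})$. By \eqref{ode}, its normal coordinates $\phi_{s}\colon B_{R}\to\bC^{n+1}$ are CR up to $O(s^{2})$. Hence $V=\pa_{s}\phi_{s}|_{s=0}$ is CR, and its Taylor series is holomorphic. Now $f=d\rho(V)$ lies in the range of the Chern--Moser operator, which is complementary to the space of normal forms. So $f=0$.

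It follows that each coefficient of weight $k$ is a linear combination of the $W_{I}$ of weight $k$, plus a polynomial in coefficients of lower weights. Induction gives the first claim. For the second, write the given polynomial in terms of the coefficients of $N_{u}$. It has no linear part, and we substitute the expressions just obtained.
\end{proof}

Set $\Box=-\sum Z_{a}Z_{\ol a}$ and $\ol\Box=-\sum Z_{\ol a}Z_{a}$, so that $\ol\Box-\Box=nZ_{0}$ on $\bH$. Let
\[
L_{j}=\Box+jZ_{0},\qquad \calP=L_{-1}L_{0}\cdots L_{n+1}.
\]
The operator $\calP$ is one of the compatibility operators of Graham \cite{G1}. The next lemma repeats his computation; for $\calO$, see also \cite{HMM}.

\begin{lem}\label{linear}
The linearizations of $\psi$ and $\calO$ are nonzero multiples of $\calP$.
\end{lem}
\begin{proof}
We may take $f$ compactly supported. Then $\{\rho>sf\}$ is the Cayley transform of a smooth perturbation of the ball. The coefficients $\varphi_{s}$ and $\psi_{s}$ of its Bergman kernel can be chosen smooth in $s$, by the construction of \cite{BS} with a parameter. Here $\varphi_{0}$ is a positive constant and $\psi_{0}=0$. With a dot for $\pa_{s}|_{s=0}$, we find
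\[
U:=\rho^{n+2}\dot K=(n+2)\varphi_{0}f\rho^{-1}+\dot\varphi+\dot\psi\,\rho^{n+2}\log\rho .
\]
By Hadamard's formula \cite{K}, $\dot K(x)$ is a constant multiple of $\int_{\bH}f(y)|K_{0}(x,y)|^{2}dy$. Thus $U$ is a superposition of the functions $(\rho(x)/|\rho(x,y)|^{2})^{n+2}$, where $\rho(x,y)$ is the polarization of $\rho$. These are eigenfunctions of the invariant Laplacian, and we get
\[
\big(\rho^{2}(\pa_{\rho}^{2}+\pa_{t}^{2})-n\rho\,\pa_{\rho}+\rho\Delta_{b}-(n+2)\big)U=0,\qquad \Delta_{b}=-\Box-\tfrac n2Z_{0}.
\]
The coefficients $f_{k}$ of $\rho^{k-1}$ in $U$ therefore satisfy
\[
k(n+3-k)f_{k}=\Delta_{b}f_{k-1}-\tfrac14Z_{0}^{2}f_{k-2},\qquad 1\le k\le n+2.
\]
For $k=n+3$, the right-hand side equals $-(n+3)\dot\psi|_{\bH}$. So $\dot\psi|_{\bH}$ is a nonzero multiple of $p_{n+3}f$, where $p_{0}=1$, $p_{1}=\Delta_{b}$ and
\[
p_{k+1}=\Delta_{b}p_{k}-\tfrac14k(n+3-k)Z_{0}^{2}p_{k-1}.
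\]
This is the recurrence for Sylvester's tridiagonal determinant, which gives
\[
p_{n+3}=\prod_{j=0}^{n+2}\big(\Delta_{b}+\tfrac12(n+2-2j)Z_{0}\big)=\pm\calP .
\]
For $\calO$, let $\rho_{s}$ be the approximate solutions of $J=1$. Then $U=\dot\rho/\rho=-f\rho^{-1}+\cdots$ has no logarithmic term, and it solves the same equation up to a nonzero multiple of $\dot\calO\rho^{n+2}$. The same recurrence applies.
\end{proof}

The operator $\calP$ is not hypoelliptic, because of its factors with $j=-1,0,n,n+1$. We now modify these factors without changing their action on the range of $D$. Let $X_{1},\dots,X_{2n}$ be the real and imaginary parts of the $Z_{\alpha}$. We call an operator $-\sum C^{kl}X_{k}X_{l}$ on $\bV$-valued functions {\em coercive} if $(C^{kl})$ is a constant positive definite hermitian matrix on $\bC^{2n}\otimes\bV$.

\begin{lem}\label{coercive}
For $-1\le j\le n+1$, there is a coercive operator $\calL_{j}$ such that $\calL_{j}D=DL_{j}$ on $\bH$.
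\end{lem}
\begin{proof}
Set $E_{ab}=-Z_{a}Z_{\ol b}$. Then $[E_{ab},D]=Z_{0}A_{ab}D$, where $A_{ab}$ acts on $\bV$ by
\[
(A_{ab}U)_{\alpha\gamma\ol\beta\ol\delta}
=\delta_{b\alpha}U_{a\gamma\ol\beta\ol\delta}+\delta_{b\gamma}U_{\alpha a\ol\beta\ol\delta}
-\delta_{a\beta}U_{\alpha\gamma\ol b\ol\delta}-\delta_{a\delta}U_{\alpha\gamma\ol\beta\ol b}.
\]
As $\sum A_{aa}=0$, the operator $D$ commutes with $\Box$. So it commutes with $L_{j}$ and with $\sum E_{ab}E_{ba}=\Box^{2}+(n-1)Z_{0}\Box$. Expanding the last commutator gives
\[
Z_{0}\Big(2\sum A_{ba}E_{ab}-Z_{0}\sum A_{ab}A_{ba}\Big)D=0 .
\]
The Casimir operator $\sum A_{ab}A_{ba}$ equals $4(n+1)$, since $\bV$ has highest weight $(2,0,\dots,0,-2)$. Hence
\[
\mathcal{B}D=0,\qquad\text{where }\ \mathcal{B}=\sum A_{ba}E_{ab}-2(n+1)Z_{0}.
\]

The hermitian form of $\sum A_{ba}E_{ab}$, evaluated on $Y_{b}=Z_{\ol b}U$, is
\[
\sum\langle A_{ba}Y_{b},Y_{a}\rangle
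=2\Big|\sum_{b}(Y_{b})_{b\gamma\ol\beta\ol\delta}\Big|^{2}-\langle(\sigma_{1}+\sigma_{2})Y,Y\rangle .
\]
Here $\sigma_{1},\sigma_{2}$ exchange the index $b$ with $\beta,\delta$ respectively. The first term is at most $2n|Y|^{2}$. The sum of all three transpositions of $b,\beta,\delta$ is nonnegative on tensors with no totally skew part, and the third transposition fixes $Y$. Thus $\sigma_{1}+\sigma_{2}\ge-1$, and the form is at most $(2n+1)|Y|^{2}$.

For $j=-1,0$, take a small $\mu>0$ and put $\lambda=(\mu-j)/(2n+2)$. Then
\[
\calL_{j}:=L_{j}-\lambda\mathcal{B}=\Big(1-\frac\mu n\Big)\Box-\lambda\sum A_{ba}E_{ab}+\frac\mu n\,\ol\Box
\]
is coercive, because $1-\mu/n-(2n+1)\lambda>0$. Complex conjugation preserves $D$ and exchanges $L_{j}$ with $L_{n-j}$, which settles $j=n,n+1$. For $0<j<n$, the operator $L_{j}=(1-j/n)\Box+(j/n)\ol\Box$ is already coercive.
\end{proof}

\begin{proof}[Proof of the proposition]
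Define $\calL_{j}$ and $D$ on $\calG$ by their expressions in the $X_{k}$. By Lemmas \ref{linear} and \ref{coercive}, there is a constant $c$ such that $\calL_{n+1}\cdots\calL_{-1}W-cD\psi$ has zero linearization. By Lemma \ref{transfer}, it is of the form $\calN_{2n+8}$. The same holds with $\calO$ in place of $\psi$.
\end{proof}

From now on, we assume that $\psi$ or $\calO$ vanishes on $M$.

\begin{lem}\label{estimate}
Let $u$ be $(R,\tau)$-flat with $\tau$ small, and let $R'<R$. For any $I$ and $k$,
\[
\sup_{B_{R'}}|W_{I}\circ e_{u}|+\|e_{u}^{*}\omega-\omega_{G}\|_{C^{k}(B_{R'})}\le C\|W\circ e_{u}\|_{L^{2}(B_{R})},
\]
where $C$ depends only on $n,R,R',I$ and $k$.
\end{lem}
\begin{proof}
We work on $B_{R}P$ with the form $\Psi_{u}^{*}\omega$. On compact sets, its constant fields have uniformly bounded coefficients, and the $W_{I}$ of weight at most $m$ are bounded. Fix a cutoff function $0\le\chi\le1$. For a polynomial $Q$ of weight $k$ in the $W_{I}$, write $\|Q\|=\|\chi^{k}Q\|_{L^{2}}$, and set
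\[
d_{k}=\max_{|I|=k-2}\|W_{I}\|,\qquad S_{k}=d_{2}+\dots+d_{k}.
\]
If $k\le2m$, then in each monomial of $\calN_{k}$ all factors but the heaviest are bounded. Hence
\begin{equation}\label{nonlinear}
\|\calN_{k}\|\le CS_{k-2}\qquad(k\le2m).
\end{equation}

Put $k=2m-1$. Let $U=\calL_{j-1}\cdots\calL_{-1}W$ and $\calL=\calL_{j}$, where $U=W$ for $j=-1$. The weight of $U$ is even and at most $k-3$. Denote by $\langle U\rangle$ the largest norm of a horizontal derivative of $U$ of total weight $k$. We claim that
\begin{equation}\label{step}
\langle U\rangle\le C\big(\langle\calL U\rangle+S_{k-1}\big).
\end{equation}

Write $X^{i}$ for any product of $i$ of the fields $X_{1},\dots,X_{2n}$. Take $U'=X^{2i}Z_{0}^{l}U$ of weight $k-1$, and let $b_{i}$ be the maximum of $\|XU'\|$ over such $U'$. By coercivity and integration by parts,
\[
\|XU'\|^{2}\le C\Big|\int\chi^{2k}\langle\calL U',U'\rangle\Big|+Cb_{i}S_{k-1}.
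\]
The commutation relations give
\[
\calL U'=X^{2i}Z_{0}^{l}\calL U+\sum C'X^{2i}Z_{0}^{l+1}U+\calN_{k+1}
\]
with constant matrices $C'$, the middle sum being absent for $i=0$. Since $Z_{0}$ is a commutator and $i+l\ge1$, the first two terms are sums of first horizontal derivatives, modulo $\calN_{k+1}$. We move that derivative onto $\chi^{2k}U'$. Using \eqref{nonlinear}, we obtain
\[
b_{i}^{2}\le C\big(\langle\calL U\rangle+b_{i-1}+S_{k-1}\big)(b_{i}+S_{k-1}),\qquad b_{-1}=0 .
\]
Induction on $i$ proves \eqref{step}.

Apply \eqref{step} to each of the $n+3$ factors in the proposition. This gives $d_{k}\le CS_{k-1}$. One integration by parts also gives $d_{l}^{2}\le C(d_{l+1}+d_{l})d_{l-1}$ for $l\ge3$, and hence $S_{k-1}\le\vartheta d_{k}+C_{\vartheta}d_{2}$ for any $\vartheta>0$. We conclude that $S_{k}\le Cd_{2}$.

Each field $X_{A}$ raises the weight by at most two. Iterate the first order Sobolev inequalities at most $\dim G$ times; they require only that $\Psi_{u}^{*}\omega$ be uniformly comparable with $\omega_{G}$. On smaller sets we obtain $|W_{I}|\le Cd_{2}$ for all weights up to $k-2\dim G\ge m+1$. We can thus repeat the argument with $m+1$ in place of $m$, and so on. Since $d_{2}\le C\|W\circ e_{u}\|_{L^{2}(B_{R})}$, this bounds every $W_{I}$. The estimate for $e_{u}^{*}\omega$ follows by differentiating \eqref{ode} in $x$.
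\end{proof}

\section{Proof of the theorem}
A biholomorphism with the ball extends smoothly to the boundary \cite{F1}, so (c) implies (a) and (b). For the converse, let $M=\pa\Omega$ with $\Omega$ $\ep$-close to the ball.

We begin by attaching a projective chart to each point and each scale. Let $\nu$ be the outer unit normal of $M$, and put $c(p)=p-\nu(p)$. Then $\|c\|_{C^{1}(M)}\le C\ep$ and $\Re\langle dc,\nu\rangle=0$. Choose unitary matrices $U_{p}$ with $U_{p}\nu(p)=o$, and set
\[
F_{p,r}(\zeta)=\delta_{1/r}\Phi\big(U_{p}(\zeta-c(p))\big),\qquad0<r\le1 .
\]
Thus $F_{p,r}(p)=0$.

\begin{lem}\label{charts}
Let $p,q\in M$ and $|F_{p,r}(q)|\le R$. Then
\[
F_{q,r}=(1+O(\ep))\,g^{-1}F_{p,r},
\]
where $g$ lies in a compact subset of $G$. This set and the constant depend only on $R$. If $r=1$, then $g\in\Phi\operatorname{U}(n+1)\Phi^{-1}$.
\end{lem}
\begin{proof}
We may assume that $U_{p}=1$. Then $q-p=(O(r),O(r^{2}))$ in $\bC^{n}\times\bC$. The vector $b=c(p)-c(q)$ is $O(\ep r)$. Integrating $\Re\langle dc,o\rangle=\Re\langle dc,o-\nu\rangle$ along a short path from $p$ to $q$, we get $\Re b_{n+1}=O(\ep r^{2})$.

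Put $\vartheta=\Im b_{n+1}$ and $E(\zeta)=e^{-i\vartheta}(\zeta+b)$. For $\zeta=o+(O(r),O(r^{2}))$, we have
\[
E(\zeta)-\zeta=(O(\ep r),O(\ep r^{2})).
\]
Hence $E'=\delta_{1/r}\Phi E\Phi^{-1}\delta_{r}$ moves the points of a fixed neighborhood of $0$ by $O(\ep)$, so that $E'=1+O(\ep)$. We have $F_{q,r}=g^{-1}E'F_{p,r}$, where
\[
g=\delta_{1/r}\Phi U\Phi^{-1}\delta_{r},\qquad U=e^{-i\vartheta}U_{q}^{-1}.
\]

It remains to bound $g$. Since $Uo=E(q-c(p))$, we have $\langle Uo,o\rangle=1+O(r^{2})$. So $U$ moves the point $\Phi^{-1}\delta_{r}(0,i)=\frac{1-r^{2}}{1+r^{2}}\,o$ by a bounded Bergman distance. As $G$ acts properly on the ball, $g$ stays in a compact set.
\end{proof}

Evaluating at $q$, we get $F_{p,r}(q)=g(0)+O(\ep)$. In particular, on bounded sets $F_{p,r}(M)$ lies within $C\ep$ of $\bH$.

For $\eta>0$, we will use the following induction hypothesis.
\begin{itemize}
\item[$H(r)$:] For all $p\in M$ and $0<r'\le r$, some frame over $p$ is $(F_{p,r'},1,\eta)$-adapted.
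\end{itemize}
The smoothness of $M$ starts the induction, at a scale over which we have no control.

\begin{lem}\label{start}
If $\eta\ge C\ep$, then $H(r)$ holds for some $r>0$.
\end{lem}
\begin{proof}
Take frames $u$ over $p$ from a compact subset of $\calG$. By \eqref{dil}, the frame $u\delta_{r}$ is $(1,\eta)$-flat for small $r$. As $r\to0$, the maps $F_{p,r}\circ\phi_{u\delta_{r}}$ converge, uniformly in $p$, to the weighted leading part of $F_{p,1}\circ\phi_{u}$. The limit is CR, so it has the form $(Az,aw+b(z))$ with $A$ invertible and $b$ quadratic. It maps $\bH$ into the limit of $F_{p,r}(M)$, which is
\[
\Im w=|z|^{2}+Q(z),\qquad|Q(z)|\le C\ep|z|^{2}.
\]
Comparing coefficients shows that $a>0$. After changing $u$ by a dilation and a unitary matrix, we may assume that $a=1$ and $A$ is positive hermitian. The same comparison then gives $A=1+O(\ep)$ and $b=O(\ep)$.
\end{proof}

We argue by contradiction. Consider a sequence of boundaries $M_{j}$ satisfying (a) or (b), which are $\ep_{j}$-close to the ball, where $\ep_{j}=\eta_{j}^{2}$ and $\eta_{j}\to0$. In the next two lemmas we suppose that $M_{j}$ satisfies $H(r_{j})$ for some $r_{j}\le1$. We drop the index $j$, and the symbol $o(\cdot)$ refers to $j\to\infty$. The first lemma reduces the error on a smaller ball.

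\begin{lem}\label{improve}
Over each $p\in M$ there is a frame $u_{p}$ which is $(F_{p,r},1/10,o(\eta))$-adapted, uniformly in $p$.
\end{lem}
\begin{proof}
It suffices to treat an arbitrary sequence of points $p$, and we may pass to subsequences. Put $F=F_{p,r}$, take an $(F,1,\eta)$-adapted frame $u$ over $p$, and write
\[
F(\phi_{u}(x))=x+\eta V(x),\qquad|V|\le1,\quad V(0)=0 .
\]

{\em The curvature is $o(\eta)$.} By Lemma \ref{estimate}, the CR structure induced by $\phi_{u}$ is spanned by fields $Z_{\ol\alpha}+\eta Y_{\ol\alpha}$, where $Y_{\ol\alpha}$ is a combination of $Z_{0},\dots,Z_{n}$ whose coefficients are bounded in $C^{\infty}$ inside $B_{1}$. We may assume that $Y\to Y^{\infty}$ smoothly and that $V\to v$ weakly-$*$ in $L^{\infty}$. The map $F\circ\phi_{u}$ is CR for this structure, and its values lie within $O(\eta^{2})$ of $\bH$. In the limit, these two facts read
\[
Z_{\ol\alpha}v+Y^{\infty}_{\ol\alpha}x=0,\qquad d\rho(v)=0 .
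\]
By the second equation, $v$ is a real vector field on $\bH$. The first then says that
\begin{equation}\label{lie}
Y^{\infty}_{\ol\alpha}\equiv[v,Z_{\ol\alpha}]\mod T^{0,1}\bH
\end{equation}
in the sense of distributions.

The Chern--Moser tensor is a smooth differential expression in $\eta Y$. Its linearization at $0$ annihilates the right-hand side of \eqref{lie} for smooth $v$, since the flow of $v$ produces spherical structures. By approximation, it does so for bounded $v$. Thus $W\circ e_{u}=o(\eta)$ locally uniformly inside $B_{1}$. Lemma \ref{estimate} now shows that $u$ is $(3/4,o(\eta))$-flat and that $Y^{\infty}=0$. Hence $v$ is a weak infinitesimal automorphism of $\bH$. Its mollifications by left translations belong to the finite dimensional space $\fg$, and so does $v$.

{\em The convergence $V\to v$ is uniform on $B_{1/4}$.} Here we use the hypothesis at a smaller scale. Fix $x_{0}\in B_{1/4}$ and a small $\lambda>0$. Put $q=\phi_{u}(x_{0})$, and take $g$ from Lemma \ref{charts}. Then $g_{\lambda}=g\delta_{\lambda}$ satisfies
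\[
F_{q,\lambda r}=(1+o(\eta))g_{\lambda}^{-1}F,\qquad g_{\lambda}(0)=x_{0}+O(\eta),\qquad g_{\lambda}B_{1}\subset B_{1/3}.
\]
Moreover, $|dg_{\lambda}|\le C_{0}\lambda$ on a neighborhood of $B_{1}$ in $\bC^{n+1}$, with $C_{0}$ independent of $\lambda$. The other constants in this step may depend on $\lambda$.

Correct $g_{\lambda}$ by a translation of size $O(\eta)$ so that it sends $0$ to $x_{0}$. By Lemma \ref{frames}(i), its image under $\Psi_{u}$ is a frame over $q$ which is $(F_{q,\lambda r},1,C\eta)$-adapted. Let $u'$ be the $(F_{q,\lambda r},1,\eta)$-adapted frame over $q$ given by $H(r)$. By Lemma \ref{frames}(ii), we have $u'=\Psi_{u}(g')$ with $g'=g_{\lambda}(1+O(\eta))$. Since $u$ is $(3/4,o(\eta))$-flat, \eqref{transition} gives
\[
\phi_{u'}=\phi_{u}\circ\xi,\qquad\xi(y)=g'y+o(\eta).
\]
By a degree argument, $\xi(B_{1})$ contains a neighborhood of $x_{0}$ independent of $j$. For $x=\xi(y)$, the adaptedness of $u'$ gives $|F(\phi_{u}(x))-g_{\lambda}y|\le C_{0}\lambda\eta+o(\eta)$. Therefore
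\[
\big|V(x)-\eta^{-1}(g_{\lambda}g'^{-1}x-x)\big|\le C_{0}\lambda+o(1).
\]
The maps $\eta^{-1}(g_{\lambda}g'^{-1}x-x)$ are precompact in $C^{0}$, and each of their limits is within $C_{0}\lambda$ of $v$. So $\limsup\sup|V-v|\le2C_{0}\lambda$ near $x_{0}$. Cover $B_{1/4}$ by finitely many such neighborhoods, and then let $\lambda\to0$.

It follows that $v(0)=0$, so $h=\exp(-\eta v)$ lies in $P$, and that $u$ is $(hF,1/4,o(\eta))$-adapted. By Lemma \ref{frames}(i), the frame $u_{p}=uh$ has the required property.
\end{proof}

The second lemma enlarges the ball.

\begin{lem}\label{extend}
For each fixed $R$, the frame $u=u_{p}$ is $(F_{p,r},R,o(\eta))$-adapted. If $r=1$, then uniformly for $x=(z,w)\in B_{R}$,
\begin{equation}\label{decay}
|W(e_{u}(x))|=\big(|w+i|^{-2}+o(1)\big)|W(u_{q})|,\qquad q=\phi_{u}(x).
\end{equation}
\end{lem}
\begin{proof}
Put $F=F_{p,r}$. Suppose that $x\in B_{R}$, and that $e_{u}(x)$ is defined and $(x^{-1}F,R',o(\eta))$-adapted for some fixed $R'>0$. Then $q=\phi_{u}(x)$ satisfies $F(q)=x+o(\eta)$. With $g$ from Lemma \ref{charts}, we have $x':=g(0)=x+o(\eta)$. The element $h=g^{-1}x'$ lies in a compact subset of $P$, and
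\[
h^{-1}F_{q,r}=(1+o(\eta))\,x^{-1}F .
\]
By Lemma \ref{frames}(i), the frame $u_{q}h$ is $(x^{-1}F,R_{0},o(\eta))$-adapted, where $R_{0}>0$ depends only on $R$. By Lemma \ref{frames}(ii),
\begin{equation}\label{match}
e_{u}(x)=u_{q}h\,(1+o(\eta)).
\end{equation}
Hence $e_{u}(x)$ is $(x^{-1}F,R_{0}/4,o(\eta))$-adapted, whatever $R'$ was.

If $y\in B_{R_{0}/16}$ lies on the same one parameter subgroup as $x$, then $e_{u}(xy)$ is defined, and it is $((xy)^{-1}F,R_{0}/16,o(\eta))$-adapted by Lemma \ref{frames}(i). Starting from $x=0$, we reach each point of $B_{R}$ in a bounded number of such steps. This proves the first claim.

For $r=1$, the map $g$ preserves the round contact form, which is $|w+i|^{-2}$ times the left invariant one. So $\lambda(h)^{2}=|w+i|^{-2}+o(1)$, and \eqref{match} gives \eqref{decay}.
\end{proof}

We can now show that $M_{j}$ satisfies $H(1)$ for all large $j$. Otherwise, along a subsequence, Lemma \ref{start} lets us choose $r\le1/2$ and $p$ such that $H(r)$ holds but no frame over $p$ is $(F_{p,2r},1,\eta)$-adapted. By Lemma \ref{extend} with $R=2$ and by \eqref{dil}, the frame $u_{p}\delta_{2}$ is $(F_{p,2r},1,o(\eta))$-adapted. This is a contradiction.

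So we may use the lemmas with $r=1$. Put $\Lambda=\sup_{q}|W(u_{q})|$, which is finite, and choose $u=u_{p}$ with $|W(u)|\ge\Lambda/2$. For fixed $R$, the frame $u\delta_{R}$ is $(1,o(1))$-flat. Apply Lemma \ref{estimate} to this frame, and cancel the factor $R^{2}$ which \eqref{dil} produces on both sides. By \eqref{decay},
\[
\frac\Lambda2\le C\Big(\int_{B_{1}}|W(e_{u}(\delta_{R}x))|^{2}dx\Big)^{1/2}
\le C\Lambda\Big(\int_{B_{1}}\frac{dx}{|R^{2}w+i|^{4}}+o(1)\Big)^{1/2},
\]
where $C$ is independent of $R$. The last integral tends to $0$ as $R\to\infty$, by dominated convergence. Fixing $R$ large and then taking $j$ large, we get $\Lambda=0$.

Thus every such sequence $M_{j}$ is eventually spherical. It follows that there is $\ep>0$ for which (a) or (b) forces $M$ to be spherical. Since $M$ is compact and simply connected, its developing map is a CR diffeomorphism onto $S$. This map and its inverse extend holomorphically by the Hartogs--Bochner theorem, which gives (c). \qed

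\begin{thebibliography}{GKLS}
\bibitem[A]{A} M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).
\bibitem[B]{B} L. Boutet de Monvel, Le noyau de Bergman en dimension 2, S\'eminaire EDP 1987--88, \'Ecole Polytechnique.
\bibitem[BS]{BS} L. Boutet de Monvel and J. Sj\"ostrand, Sur la singularit\'e des noyaux de Bergman et de Szeg\H o, Ast\'erisque 34--35 (1976).
\bibitem[CS]{CS} A. \v Cap and J. Slov\'ak, Parabolic Geometries I, Amer. Math. Soc., 2009.
\bibitem[CM]{CM} S. S. Chern and J. K. Moser, Real hypersurfaces in complex manifolds, Acta Math. 133 (1974).
\bibitem[CE]{CE} S. N. Curry and P. Ebenfelt, Bounded strictly pseudoconvex domains in $\bC^{2}$ with obstruction flat boundary II, Adv. Math. 352 (2019).
\bibitem[EZ]{EZ} M. Engli\v s and G. Zhang, Ramadanov conjecture and line bundles over compact Hermitian symmetric spaces, Math. Z. 264 (2010).
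\bibitem[F1]{F1} C. Fefferman, The Bergman kernel and biholomorphic mappings of pseudoconvex domains, Invent. Math. 26 (1974).
\bibitem[F2]{F2} C. Fefferman, Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains, Ann. of Math. 103 (1976).
\bibitem[F3]{F3} C. Fefferman, Parabolic invariant theory in complex analysis, Adv. Math. 31 (1979).
\bibitem[Fr]{Fr} C. Frances, Sur le groupe d'automorphismes des g\'eom\'etries paraboliques de rang 1, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[G1]{G1} C. R. Graham, Compatibility operators for degenerate elliptic equations on the ball and Heisenberg groups, Math. Z. 187 (1984).
\bibitem[G2]{G2} C. R. Graham, Scalar boundary invariants and the Bergman kernel, Lecture Notes in Math. 1276, Springer, 1987.
\bibitem[G3]{G3} C. R. Graham, Higher asymptotics of the complex Monge--Amp\`ere equation, Compositio Math. 64 (1987).
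\bibitem[GKLS]{GKLS} J. Gregorovi\v c, I. Kossovskiy, S.-Y. Li and K. Shi, Strong Ramadanov conjecture for real ellipsoids in $\bC^{2}$: two approaches, arXiv:2607.23185.
\bibitem[H]{H} K. Hirachi, The second variation of the Bergman kernel of ellipsoids, Osaka J. Math. 30 (1993).
\bibitem[HMM]{HMM} K. Hirachi, T. Marugame and Y. Matsumoto, Variation of total $Q$-prime curvature on CR manifolds, Adv. Math. 306 (2017).
\bibitem[K]{K} G. Komatsu, Hadamard's variational formula for the Bergman kernel, Proc. Japan Acad. Ser. A 58 (1982).
\bibitem[LM]{LM} J. M. Lee and R. Melrose, Boundary behaviour of the complex Monge--Amp\`ere equation, Acta Math. 148 (1982).
\bibitem[LPZ]{LPZ} A. Loi, M. Palmieri and F. Zuddas, The Szeg\H o log-term and local rigidity of K\"ahler--Einstein polarizations of compact Hermitian symmetric spaces, arXiv:2611.12708.
\bibitem[LT]{LT} Z. Lu and G. Tian, The log term of the Szeg\H o kernel, Duke Math. J. 125 (2004).
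\bibitem[R]{R} I. P. Ramadanov, A characterization of the balls in $\bC^{n}$ by means of the Bergman kernel, C. R. Acad. Bulgare Sci. 34 (1981).
\bibitem[Re]{Re} E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, Acta Math. 104 (1960).
\bibitem[TV]{TV} G. Tian and J. Viaclovsky, Bach-flat asymptotically locally Euclidean metrics, Invent. Math. 160 (2005).
\end{thebibliography}

\end{document}
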